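# Finite-time blow-up for gravity water waves from smooth localized graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a three-dimensional gravity water wave that starts from Schwartz data on a graph and whose velocity and curvature become infinite in finite time, at a single point and before any splash. The singularity is the pinch-off of an air cavity, and it obeys the law predicted by Eggers, Fontelos, Leppinen and Snoeijer. In two dimensions we prove the conjecture of Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano that a graph can turn over and splash.

## 1. Introduction

An infinitely deep ideal fluid occupies $\Omega(t)\subset\mathbb R^d$, below a free surface $\Gamma(t)$ that moves with the velocity $\nabla\phi$. The gravity water wave equations are
$$\Delta\phi=0\ \text{ in }\Omega(t),\qquad \nabla\phi\to0\ \text{ at infinity},\qquad \phi_t+\tfrac12|\nabla\phi|^2+gx_d=0\ \text{ on }\Gamma(t).\tag{1.1}$$
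We consider data $\Gamma(0)=\{x_d=\eta_0\}$ and $\phi|_{\Gamma(0)}=\psi_0$.

### Previous results

Local well-posedness, with overhanging surfaces allowed, is due to Wu [18]. Small localized data give global solutions for $d=3$ [11, 19] and for $d=2$ [1, 13]. See [12] for non-localized data when $d=3$. Alazard and Delort [1] single out the complementary question of whether the lifespan can be finite. The best known results are the following.

- Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [4] constructed *splashes*, and Coutand and Shkoller [8] extended them to $d=3$. The surface touches itself, but the surface and velocity stay smooth. These solutions start from overhanging surfaces.
- A graph can turn over [6]. That it can turn over and then splash is Conjecture 1.1 of [5], recalled in [1].
- Loss of regularity is known in other settings. It occurs for data that already have angled crests [7]. It occurs when an entire enclosed cavity disappears, as for Rayleigh's spherical bubble and the cavities of Luo and Yang [15]. With surface tension, there are self-similar solutions, asymptotic to a wedge, that form a corner [3].

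To our knowledge it was open, for both $d=2$ and $d=3$, whether a solution of (1.1) with a connected surface and smooth localized data can lose regularity in finite time. See Liu and Pego [14] for a discussion.

### New results

**Theorem 1 (blow-up).** *Let $d=3$ and $g\ge0$. There are radial, real-analytic Schwartz functions $\eta_0,\psi_0$ and a time $T<\infty$ with the following properties. The solution exists on $[0,T)$. Its flow map $X(t):\Gamma(0)\to\Gamma(t)$ is an embedding, and $X-\mathrm{id}\in C^1([0,T);H^k)$ for every $k$. As $t\uparrow T$:*

1. *$X(t)$ converges uniformly. The limit sends one circle to a point and is an embedding off that circle. Off the circle, $X$ converges in $C^2_{\rm loc}$ and $X_t$ converges in $C^1_{\rm loc}$.*
2. *Near that point $\Gamma(t)$ is a tube $r=\mathsf R(z,t)$. Its least radius $R_{\min}(t)$, attained at $z_*(t)$, satisfies*
$$\frac{d\log R_{\min}}{d\log(T-t)}=\frac12+\frac{1+o(1)}{4\sqrt{|\log(T-t)|}}.\tag{1.2}$$
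*For some $\ell(t)=(T-t)^{1/2}e^{o(\sqrt{|\log(T-t)|})}$, we have $\mathsf R(z_*+\ell y,t)^2/R_{\min}^2\to1+y^2$ locally uniformly.*
3. *At the neck, one principal curvature has modulus $1/R_{\min}\to\infty$, and*
$$|\nabla\phi|\sim\frac{R_{\min}}{2(T-t)}=(T-t)^{-1/2}e^{-(\frac12+o(1))\sqrt{|\log(T-t)|}}\to\infty .$$

Formula (1.2) is the bubble pinch-off law, derived formally in [10] by slender-body asymptotics. By scaling, the initial energy, amplitude and velocity can all be made arbitrarily small.

**Theorem 2 (from graph to splash).** *Let $d=2$ and $g\ge0$. There is a real-analytic, finite-energy solution on an interval $[0,T]$ that starts from the graph of an $H^\infty$ function. The curve $\Gamma(t)$ is embedded for $t<T$ and is not a graph for $t$ near $T$. The curve $\Gamma(T)$ is regular and touches itself at exactly one point.*

The initial graphs in both theorems are very steep. We do not claim stability under non-axisymmetric perturbations, or curvature blow-up for $d=2$.

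### Method

We start from a long thin well in the ocean. As in [10], its squared radius $S$ should satisfy $S_{tt}\approx S_t^2/(4SL)$, where $L$ is the logarithm of the slenderness of the neck. So $S$ is almost linear in time and reaches zero.

We follow the exact solution through infinitely many Cauchy–Kovalevskaya steps. Each step loses some analyticity, but the neck shortens faster. The radius of analyticity *relative to the neck* is therefore restored after every step.

Besides standard elliptic theory we use the following theorem.

**Nishida's theorem [16].** *Let $E_s$, $s_1\le s\le s_0$, be Banach spaces with $E_s\subset E_{s'}$ and $\|\cdot\|_{s'}\le\|\cdot\|_s$ for $s'<s$. Suppose that for all $s'<s$ and all $v,v'$ in the unit ball of $E_s$,*
$$\|\mathcal F(0)\|_{s'}\le\frac B{s_0-s'},\qquad\|\mathcal F(v)-\mathcal F(v')\|_{s'}\le\frac{B\|v-v'\|_s}{s-s'}.$$
*Then $v_t=\mathcal F(v)$, $v(0)=0$, has a unique solution that is $C^1$ with values in the unit ball of $E_s$ for $|t|<c(s_0-s)/B$. The constant $c$ is absolute.*

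Sections 2–7 prove Theorem 1. Section 8, which is independent of them, proves Theorem 2.

## 2. Data and function spaces

Replacing $(\Gamma(t),\phi(t))$ by $(\Gamma(kt),k\phi(kt))$ multiplies $g$ by $k^2$. So we may take $g\ge0$ as small as we like.

Use cylindrical coordinates $(r,\vartheta,z)$. Let $h$ be large, set $\Lambda=h^{30}$, and move the sea level to $z=\Lambda$. Implicit constants are absolute unless stated otherwise. In particular they do not depend on $h$. *Symmetric* means invariant, or equivariant, under the $O(2)$ action fixing the axis.

### The initial surface

Let
$$G=e^{1-r^2}+\frac{\sinh z}{\sinh\Lambda}-1,\qquad\Gamma_0=\{G=0\}.$$
This is the graph of $\Lambda$ plus a radial Schwartz function. It is a plane with a well of radius about $1$ and depth about $2\Lambda$. We have $|\nabla G|\gtrsim1$ on $\Gamma_0$, and $G$ is uniformly bounded on a complex unit neighbourhood of $\Gamma_0$. For $|\operatorname{Re}z|\le7\Lambda/8$, the middle term of $G$ is $O(e^{-\Lambda/8})$.

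Points $x\in\Gamma_0$ label the fluid particles. On the wall of the well we use the labels $(\alpha,\vartheta)$, where $\alpha=x_3$.

### Complex reparametrizations

We measure analyticity by the parameter trick (cf. [2]). Let $\chi\in[0,1]$ be a fixed smooth function of $x_3/\Lambda$, equal to $0$ for $|x_3|\le\Lambda/4$ and to $1$ for $|x_3|\ge\Lambda/2$. Put $\nu=(\partial_1G,\partial_2G,\chi\partial_3G)$, so that $\nu\cdot\nabla G\gtrsim1$ on $\Gamma_0$.

For $\lambda\in\mathbb C^3$ with $|\lambda|:=\max|\lambda_j|\le c$, define
$$P_\lambda(x)=x+\big(\chi\lambda_1,\ \chi\lambda_2,\ (\chi+h(1-\chi))\lambda_3\big)+\mu\,\nu(x),$$
where $\mu=O(|\lambda|)$ solves $G(P_\lambda(x))=0$. The implicit function theorem applies uniformly, because the large axial shift occurs only where $G$ is exponentially close to being independent of $z$. We obtain the following properties.

- **(P1)** $P_\lambda$ is holomorphic in $\lambda$, and $\nabla(P_\lambda-\mathrm{id})=O(|\lambda|)$ in every $C^k$. For real $\lambda$ it is a diffeomorphism of $\Gamma_0$.
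- **(P2)** Where $|\alpha|\le\Lambda/4$, it is the shift $\alpha\mapsto\alpha+h\lambda_3$.
- **(P3)** If $f$ is symmetric and $F=f\circ P_\lambda$, then $\nabla F$ is a linear combination of $F$ and $\partial_\lambda F$. The coefficients are holomorphic in $\lambda$ and bounded in every $C^k$.

To check (P3), note that the vectors $\partial_{\lambda_j}P_\lambda$ span the tangent plane uniformly where $\chi=1$. Elsewhere use $\partial_{\lambda_3}P_\lambda/(\chi+h(1-\chi))$ and the rotation field. The derivative of $f$ along the rotation field is $0$ or $e_3\times f$.

### The initial velocity

Take a line sink in the well together with its image in the sea level:
$$\phi_0(x)=\frac14\int_{-3\Lambda/4}^{3\Lambda/4}e^{-\zeta^2/h^2}\Big(\frac1{|x-\zeta e_3|}-\frac1{|x-(2\Lambda-\zeta)e_3|}\Big)d\zeta .$$
Since $\phi_0=0$ on $\{z=\Lambda\}$, the trace $\psi_0$ has Gaussian decay, also on $P_\lambda(\Gamma_0)$. At the point $P_\lambda(x)$, with height $z$,
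$$\nabla\phi_0=-\tfrac12e^{-z^2/h^2}e_r+O\big(h^{-1/2}(1+|x|/h)^{-2}\big).\tag{2.1}$$
The first term is omitted if $|x_3|\ge\Lambda/2$. The error bound also holds for $x$-derivatives.

Indeed, for $|x_3|\ge\Lambda/2$ the integrand can be bounded directly. For $|x_3|\le\Lambda/2$, deform the contour so that $\operatorname{Im}\zeta=\operatorname{Im}z$ when $|\operatorname{Re}\zeta|\le5\Lambda/8$. Then use $\int r(r^2+\zeta^2)^{-3/2}d\zeta=2/r$ and the oddness of the axial kernel. The error is $O(h^{-1}\log h\,(1+|x|/h)^{-2})$.

### Cells

Let $X:\Gamma_0\to\mathbb R^3$ be symmetric. On the wall write
$$X=R(\alpha)e_r+Z(\alpha)e_3,\qquad S=R^2 .$$
Put $\rho=R$ on $\mathcal M=\{|\alpha|\le\Lambda/8\}$ and $\rho=1$ elsewhere.

Let $B_x=\Gamma_0\cap B(x,1)$. For $x\in\mathcal M$ at height $\alpha$, let $\pi_x(\alpha',\vartheta)=(\alpha+\rho(x)(\alpha'-\alpha),\vartheta)$. For other $x$, let $\pi_x=\mathrm{id}$. The *cell* at $x$ is $\pi_x(B_x)$. Define
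$$|F|_{k,x}=\|F\circ\pi_x\|_{C^{k,1/2}(B_x)},\qquad[\xi]_x=\rho(x)^{-1}\|\nabla(\xi\circ\pi_x)\|_{C^{1,1/2}(B_x)},\qquad[\xi]=\sup_x[\xi]_x,$$
$$\operatorname{def}_xX=\big\|\nabla\big(\rho(x)^{-1}X\circ\pi_x-\mathrm{id}\big)\big\|_{C^{1,1/2}(B_x)}.$$

Call $X$ *regular* if $0<\rho\le2$ and $\operatorname{def}_xX\le c_0$ for all $x$, where $c_0$ is a small absolute constant.

For regular $X$ we have $|R_\alpha|+|Z_\alpha-1|\lesssim c_0$ on $\mathcal M$. The map $X-\mathrm{id}$ has small Lipschitz constant on each of the two remaining pieces, and so does $X_3-x_3$ on all of $\Gamma_0$. Consequently:

- $X$ is an embedding, and intrinsic and Euclidean distances on $\Gamma=X(\Gamma_0)$ are comparable.
- In the ball $B(X(x),c\rho(x))$, rescaled to unit size, $\Gamma$ is a graph with bounded $C^{2,1/2}$ norm.
- A cell has area $\approx\rho$ in $\Gamma_0$, and its image has diameter $\approx\rho$.

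### Norms

A *frame* is a triple $(\alpha_*,\ell,\tau)$, consisting of a neck label, an axial length and a time scale. Put
$$a=R(\alpha_*),\quad U=\frac a\tau,\quad\varepsilon=\frac a\ell,\quad L=\log\frac1\varepsilon,\quad\omega(x)=1+\frac{\operatorname{dist}(x,\{\alpha=\alpha_*\})}\ell .$$
With integrals taken against area on $\Gamma_0$, set
$$\|F\|_\gamma=\Big(\frac1\ell\int\omega^{2\gamma}|F|_{2,x}^2\Big)^{1/2}+\sup_x\omega^\gamma|F|_{2,x},\qquad\|F\|'_\gamma=\Big(\frac1\ell\int\omega^{2\gamma}\rho^2|F|_{1,x}^2\Big)^{1/2}.$$
Then
$$\|F_1F_2\|_{\gamma+\gamma'}\lesssim\|F_1\|_\gamma\|F_2\|_{\gamma'},\qquad\|F_1F_2\|'_{\gamma+\gamma'}\lesssim\|F_1\|_\gamma\|F_2\|'_{\gamma'}.\tag{2.2}$$

Suppose $f$ is real and symmetric, and $f\circ P_\lambda$ extends holomorphically from real $\lambda$ to $|\lambda|<s\ell/h$. We write $\|f\|_{\gamma,s}$ and $\|f\|'_{\gamma,s}$ for the suprema of the two norms of $f\circ P_\lambda$ over this polydisc. In terms of $y=(\alpha-\alpha_*)/\ell$, such an $f$ is holomorphic near the neck for $|\operatorname{Im}y|<s$.

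### The equations on the boundary

Identify functions on $\Gamma$ and $\Gamma_0$ through $X$. Let $Hf$ be the harmonic extension of $f$ to the fluid that tends to $0$ at infinity. Put $\mathcal Nf=\mathcal N[X]f=(\nabla Hf)\circ X$ and $b=g(X_3-\Lambda)$. We solve
$$X_t=u,\qquad u_t=A:=\sum_ju_j\mathcal Nu_j-\mathcal N\big(\tfrac12u\cdot u+b\big),\qquad\psi_t=\tfrac12u\cdot u-b.\tag{2.3}$$
If also $u=\mathcal N\psi$, then $\phi=H\psi$ solves (1.1) with sea level $\Lambda$.

A state is **good** in a given frame if the following hold.

- **(a)** $X$ is regular and $\rho\ge a/2$. For $|\lambda|<s_0\ell/h$, the map $X\circ P_\lambda$ is holomorphic in $\lambda$ and $[X\circ P_\lambda-X]\le c_1$.
- **(b)** $\varepsilon\le2/h$, $\ \ell\le2h$, and $|\alpha_*|+L\ell\le h^2$.
- **(c)** $\|u\|_{1/8,s_0}\le MU$.
- **(d)** $\|b\|_{1/8,s_0}+g\tau U\le\varepsilon^2U^2$, $\ \|\psi\|_{1/8,s_0}<\infty$, and $u=\mathcal N\psi$.

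The constants will be fixed in the order $c_0,c_1,s_0,M,\theta,K,N,h,g$.

## 3. Two linear estimates

**Lemma 3.** *Let $X$ be regular, assume (b), and let $0\le\gamma\le1/4$. If $c_1$ is small, then $\mathcal N[X+\xi]$ extends holomorphically to complex $\xi$ with $[\xi]<3c_1$, and*
$$\|\mathcal N[X+\xi]F\|'_\gamma\lesssim\|F\|_\gamma .$$
*No symmetry of $\xi$ or $F$ is needed.*

*Proof.* The function $\tilde\rho(p)=\inf_x(\rho(x)+|p-X(x)|)$ is $1$-Lipschitz and comparable to $\rho$ on $\Gamma$. Take a partition of unity on $\mathbb R^3$ subordinate to balls of radius $c\tilde\rho$.

On balls close to $\Gamma$, extend $\xi$ constantly in the local graph direction. On the other balls, use its value at a point of $\Gamma$ nearest to the centre. Since the two distances on $\Gamma$ are comparable, neighbouring extensions differ by $O([\xi]\tilde\rho)$. Patching gives a linear extension $E\xi$ with $\nabla E\xi=O([\xi])$ in $C^{1,1/2}$ on each rescaled ball.

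Put $\Phi=\mathrm{id}+E\xi$ and
$$\mathsf A=\det(D\Phi)\,D\Phi^{-1}D\Phi^{-T}=I+O(c_1).$$
Extend $F$ in the same way near $\Gamma$, and by zero on the other balls. Call this *collar extension* $\tilde F$.

Let $p_*=Z(\alpha_*)e_3$ and $W=(1+|p-p_*|/\ell)^\gamma$. On the collar $W\approx\omega^\gamma$. A cell contributes $O(\rho|F|_{2,x}^2)$ to the Dirichlet integral and has area $\approx\rho$ in $\Gamma_0$. Hence
$$\int W^2|\nabla\tilde F|^2\lesssim\int_{\Gamma_0}\omega^{2\gamma}|F|^2_{2,x}.\tag{3.1}$$

By Lax–Milgram there is a unique $w=\tilde F+v$ with $v\in\dot H^1_0(\Omega)$ and $\operatorname{div}(\mathsf A\nabla w)=0$. Define
$$\mathcal N[X+\xi]F=D\Phi^{-T}\nabla w|_\Gamma .$$
For real $\xi$, the map $\Phi$ is bi-Lipschitz and this agrees with the original definition.

Test the equation with $W^2\bar v$, first truncating $W$ from above. For $V=Wv$, Hardy's inequality gives
$$\|V\nabla\log W\|_2\le2\gamma\|\nabla V\|_2\le\tfrac12\|\nabla V\|_2 .$$
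Therefore
$$\operatorname{Re}\int\mathsf A\nabla v\cdot\nabla(W^2\bar v)\ge(\tfrac34-Cc_1)\|\nabla V\|_2^2,$$
and so $\|W\nabla w\|_2\lesssim\|W\nabla\tilde F\|_2$.

The boundary Schauder estimate holds for small complex perturbations of $\Delta$. It bounds $\rho^2|\nabla w|^2_{1,x}$ by a constant times
$$\rho^{-1}\int_{\Omega\cap B(X(x),C\rho)}|\nabla w|^2$$
plus the average of $|F|^2_{2,x'}$ over nearby cells. Multiply by $\omega^{2\gamma}$ and integrate in $x$. Each point lies in these balls only for a set of labels of area $O(\rho)$, so the estimate follows.

The construction is pointwise holomorphic in $\xi$ and bounded, hence holomorphic. ∎

For real $\lambda$ we have
$$(\mathcal N[X]f)\circ P_\lambda=\mathcal N[X\circ P_\lambda](f\circ P_\lambda).$$
By Lemma 3 the right side supplies the holomorphic extension. Thus the lemma also holds for the analytic norms, with no loss in $s$.

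**Lemma 4.** *Assume (a) and (b). For $0<\delta<s\le s_0$ and $1/16\le\gamma\le1/4$,*
$$\|f\|_{\gamma-1/16,\,s-\delta}+\varepsilon\|f\|_{\gamma,\,s-\delta}\lesssim\frac1a\Big(\frac1{\sqrt\delta}+\frac{\sqrt\varepsilon}\delta\Big)\|f\|'_{\gamma,s}.$$

*Proof.* Write $F=f\circ P_\lambda$.

On $\mathcal M$, symmetry and (P2) give $|F|_{2,x}\lesssim|F|_{1,x}+\rho|\partial_\alpha F|_{1,x}$. By Cauchy's estimate, $\partial_\alpha$ costs $1/(\delta\ell)$. Since $\rho\ge a/2$, the integral part of the norm is at most $Ca^{-1}(1+\varepsilon/\delta)\|f\|'_{\gamma,s}$.

There are two ways to pass from the integral to the supremum.

- Averaging over neighbouring cells costs $(\ell/a)^{1/2}=\varepsilon^{-1/2}$.
- The mean value inequality on a complex $\alpha$-disc of radius $\delta\ell/2$ costs $\delta^{-1/2}$. Here $\rho$ and $\omega$ vary by bounded factors along the real diameter. For $\rho$ this follows from the angular derivative in (a).

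Finally,
$$(1+\varepsilon/\delta)\min(\varepsilon^{-1/2},\delta^{-1/2})\le\delta^{-1/2}+\sqrt\varepsilon/\delta .$$
No weight has been lost on $\mathcal M$.

Off $\mathcal M$, by (P3) the extra derivative costs $h/(\delta\ell)$. Passing to the supremum costs $1+\sqrt\ell\lesssim\sqrt h$. The total factor is $h^{3/2}\varepsilon/(\delta a)$. This suffices, because $\omega^{-1/16}\lesssim h^{-29/16}$ there, and $h^{3/2}\varepsilon^2\lesssim\sqrt\varepsilon$. ∎

## 4. One time step

**Proposition 5.** *For every $M\ge1$ there is $\theta\in(0,1/4)$ such that, for large $h$, a good state at time $t_0$ generates a water wave on $[t_0,t_0+\theta\tau]$. Put $\sigma=s_0\theta/20$ and keep the norms of time $t_0$. Throughout the step,*
$$\|u\|_{1/8,\,s_0-\sigma}\le(M+1)U,\qquad\|b\|_{1/8,\,s_0-\sigma}\le2\varepsilon^2U^2,\tag{4.1}$$
*and $[X(t)\circ P_\lambda-X(t_0)]\le2c_1$ for $|\lambda|<(s_0-\sigma)\ell/h$. Moreover $A=A^0+A^1$, with*
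$$\|A^0\|_{3/16,\,s_0-2\sigma}+\varepsilon^{-1}\|A^1\|_{1/8,\,s_0-2\sigma}\le C_MU/\tau.\tag{4.2}$$

*Proof.* Use the time unit $\tau$, the norms $\|\cdot\|_{1/8,s}$ for $s_0-\sigma\le s\le s_0$, and the unknown
$$v=\Big(\frac{X-X(t_0)}{c_2a},\ \frac{u-u(t_0)}U,\ \frac{b-b(t_0)}{\varepsilon^2U^2}\Big).$$
The equation for $b$ is $b_t=gu_3$. Choose $c_2$ so that $[(X-X(t_0))\circ P_\lambda]\le c_1$ on the unit ball. Lemma 3 then applies on this ball, and holomorphy gives Lipschitz dependence on $X$.

Put $A^1=-\mathcal Nb$ and $A^0=A-A^1$. By (2.2) and Lemma 3,
$$\|A^0\|'_{1/4,s}\lesssim M^2U^2,\qquad\|A^1\|'_{1/8,s}\lesssim\varepsilon^2U^2,\tag{4.3}$$
and the corresponding Lipschitz bounds hold.

Apply Lemma 4, using $U^2/a=U/\tau$ and $\delta^{-1/2}\le\sqrt\sigma/\delta$ for $\delta\le\sigma$. The equations for $X$ and $b$ lose no derivatives. The hypotheses of Nishida's theorem therefore hold with $B=C(M)(\sqrt\sigma+\sqrt\varepsilon)$, where $C(M)$ does not depend on $\theta$.

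For large $h$ we have $\varepsilon\le\sigma$. The solution then exists at radius $s_0-\sigma$ for a time $c\sqrt{s_0\theta}/C(M)$. This exceeds $\theta$ if $\theta$ is small. Lemma 4 and (4.3) give (4.2).

It remains to show that $e=u-\mathcal N\psi$ vanishes. For $\phi=H\psi$, the functions $\phi_t$ and $\partial_j\phi$ are harmonic and tend to zero at infinity. Their traces are $\psi_t-u\cdot\mathcal N\psi$ and $(\mathcal N\psi)_j$. Hence
$$\partial_t(\mathcal N\psi)=\mathcal N(\psi_t-u\cdot\mathcal N\psi)+\sum_ju_j\,\mathcal N\big((\mathcal N\psi)_j\big).$$
Subtracting this from (2.3) gives
$$e_t=\sum_ju_j\mathcal Ne_j-\mathcal N(u\cdot e),\qquad e(t_0)=0 .$$
The right side is linear in $e$, with norm $O(1/\delta)$ from radius $s$ to radius $s-\delta$. The constant may depend on the state. Iterating $k$ times with $\delta\approx1/k$ bounds $e$ by $C(C'(t-t_0))^k$. So $e=0$ on an interval of fixed length, and repeating the argument covers the step. ∎

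## 5. The acceleration at the neck

**Lemma 6.** *Fix $Y\ge1$. For large $h$ the following hold during the step, with constants $C,c>0$ depending only on $M$ and $Y$. In $C^3$ with respect to $y\in[-Y,Y]$,*
$$S_{tt}=\frac{|u|^2}L+O(L^{-1-c}U^2).\tag{5.1}$$
*On the rectangle $|\operatorname{Re}y|\le Y$, $|\operatorname{Im}y|\le s_0-3\sigma$,*
$$|S_{tt}|\le CL^{-c}U^2,\qquad|\partial_tu_z|\le C\varepsilon U/\tau,\qquad|\partial_tZ_\alpha|\le C\varepsilon/\tau.\tag{5.2}$$

*Proof.* Fix $t$. Choose units in which $\ell=U=1$, so that $\tau=\varepsilon$, and centre $z$ at the neck. Put $f=\frac12u\cdot u+b$ and $w=Hf$. We also write $u$ for $\nabla\phi$ inside the fluid. Constants may depend on $M$ and $Y$.

By Proposition 5 and Cauchy's estimates, all $y$-derivatives of $u$, $f$, $Z$ and $\log R$ are bounded on $\mathcal M$, and $Z_y$ is close to $1$. In particular
$$R=\varepsilon\, e^{O(1+|y|)}.\tag{5.3}$$

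*Local reduction.* For bounded $y$ with $|\operatorname{Im}y|<s_0-2\sigma$, Lemmas 3 and 4 give $\nabla u,\nabla w=O(1/\varepsilon)$ on the surface. From $u_y=R_y\partial_ru+Z_y\partial_zu$ we get $\partial_zu=O(1)$. Likewise $\partial_zw=O(1)$. These bounds hold with all $y$-derivatives on slightly smaller strips.

Since $A=\nabla(\frac12|u|^2-w)$, we find $A_z=O(1)$. Together with $\partial_tZ_y=\partial_yu_z=O(1)$, this gives the last two bounds in (5.2).

The identities $\partial_ru_r=-u_r/R-\partial_zu_z$ and $\partial_ru_z=\partial_zu_r$ give
$$S_{tt}=2u_r^2+2RA_r=2m+O(\varepsilon),\qquad m:=-R\partial_rw+RR_z\partial_zw.\tag{5.4}$$
Here, and in the rest of the proof, the tube is parametrized by $z$. The flux $m$ and all its derivatives are $O(1)$.

*Smallness of $w$ in the bulk.* Let $\zeta(z)$ be a cutoff equal to $1$ for $|z|\le\sqrt L$ and to $0$ for $|z|\ge2\sqrt L$. By (b), its support meets the surface only in $X(\mathcal M)$. By (5.3), $\log(1/R)\ge L/2$ there. Extend $\zeta f$ by
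$$F_1=(\zeta f)(z)\,\frac{\log_+(1/r)}{\log(1/R(z))}.$$
Direct integration gives $\|\nabla F_1\|_2^2\lesssim L^{-1/2}$.

Extend $(1-\zeta)f$ by its collar extension $F_2$. By (3.1) and (4.1), $\|\nabla F_2\|_2^2\lesssim L^{-1/8}$. The Dirichlet principle and Sobolev's inequality give $\|w-F_1-F_2\|_6\lesssim L^{-1/16}$. Thus
$$\|w\|_{L^2(\Omega\cap\{r<1,\ |z|<5Y\})}\lesssim L^{-1/16}.\tag{5.5}$$

*The flux.* Let $\varphi\in C_c^\infty(-5Y,5Y)$. Let $k(r)$ be a cutoff equal to $1$ for $r\le1/2$ and to $0$ for $r\ge1$. The function $\Psi=\varphi(z)k(r)\log(1/r)$ satisfies $\|\Delta\Psi\|_{L^2(\Omega)}\lesssim\|\varphi\|_{C^2}$. Green's identity reads
$$2\pi\int\Big[\varphi\Big(m\log\frac1R-f\Big)-\varphi'fRR_z\log\frac1R\Big]dz=-\int_\Omega w\,\Delta\Psi .$$
By (5.5), the function $e=m\log(1/R)-f$ is $O(L^{-1/16})$ in $H^{-3}$. It is also $O_j(L)$ in every $H^j$. Interpolating with $j$ large gives $e=O(L^{-1/20})$ in $C^3[-4Y,4Y]$.

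Since $\log(1/R)=L+O(1)$ in $C^3$, we get $m=f/L+O(L^{-21/20})$. With (5.4) and $b=O(\varepsilon^2)$, this proves (5.1), even for $|y|\le2Y$.

Finally, $S_{tt}$ is $O(1/L)$ on that real interval. By (5.4) it is bounded on a complex rectangle slightly larger than the one in (5.2). The two-constants theorem gives the first bound in (5.2). ∎

## 6. The induction

Put $Q=-S_t$ and $D=S/Q$. Thus $D$ is the time in which the tube would close if $S_t$ stayed constant. We choose the frame by
$$D_\alpha(\alpha_*)=0,\qquad\tau=D(\alpha_*),\qquad\ell^2=2\tau/D_{\alpha\alpha}(\alpha_*).$$
By (2.1), at $t_0=0$ there is such a frame with $\alpha_*=o(h)$, and with $a$, $\tau$ and $\ell/h$ all equal to $1+o(1)$ as $h\to\infty$.

Set $t_{n+1}=t_n+\theta\tau_n$. A subscript $n$ denotes a quantity at time $t_n$, and $\alpha_n=\alpha_*(t_n)$. Let
$$\mathcal R_n=\{\alpha_n+\ell_ny:\ |\operatorname{Re}y|\le K+1,\ |\operatorname{Im}y|\le s_0+\sigma\}.$$

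For $0\le p\le1$ define the model profiles
$$\mathcal S_p(y)=1+(1-p)\frac{1-e^{-py^2}}p,\qquad\mathcal Q_p(y)=e^{-py^2},$$
with $\mathcal S_0=1+y^2$. They describe $S=1-te^{-\alpha^2/h^2}$ in its own frame at time $t=1-p$. For real $y$ and $|y'-y|\le3s_0$, uniformly in $p$,
$$1\le\mathcal S_p(y)\le1+y^2,\qquad\frac{\mathcal S_p(y')}{\mathcal S_p(y)}=1+O(s_0),\qquad\frac{|\mathcal Q_p(y')|^2}{\mathcal S_p(y)}\lesssim\frac1{1+y^2}.\tag{6.1}$$
These follow from $\operatorname{Re}y'^2\ge y^2/2-1$, from $(1-e^{-x})/x\ge e^{-x/2}$, and from $e^{py^2}\mathcal S_p(y)\ge1+y^2$.

**Proposition 7.** *The constants can be chosen so that, for every $n$, the solution exists up to $t_n$ and its state there is good. Moreover, for some $p\in[0,1]$, on $\mathcal R_n$,*
$$\Big|\frac S{a_n^2}-\mathcal S_p\Big|+\Big|\frac{\tau_nQ}{a_n^2}-\mathcal Q_p\Big|\le\frac1K,\qquad|u_z|\le\varepsilon_n^{1/4}U_n.\tag{6.2}$$

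*Proof.* Assume the claim at all indices $j<n$. The argument includes the case $n=0$. Proposition 5 constructs the solution up to $t_n$, and we use Lemma 6 with $Y=K+2$.

Below, $o(1)$ denotes a quantity that tends to zero as $h\to\infty$, uniformly in the indices, with $M,\theta,K,N$ fixed.

**Step 1: the frame.** Consider the step starting at $t_j$, and the interval $|y|\le s_0/4$. For large $K$, (6.2) shows that $D/\tau_j$ initially has bounded derivatives there and second derivative at least $1$. By (6.2) and (5.2), $|u_r|\approx U_j$ and $u_z=O(\varepsilon_j^{1/4}U_j)$ during the step. So (5.1) gives, in $C^3_y$,
$$D_t=-1+\frac{S_{tt}}{4u_r^2}=-1+\frac1{4L_j}+O(L_j^{-1-c}).$$
Constants in this step may depend on $M$ and $K$.

The nondegenerate minimum of $D$ therefore persists. Differentiating the equations that define the frame gives
$$\tau'=-1+\frac1{4L}+O(L^{-1-c}),\qquad\tau(\log a^2)'=-1+O(L^{-1-c}),$$
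$$\tau\Big(\log\frac\tau{\ell^2}\Big)'=O(L^{-1-c}),\qquad\frac{\tau\alpha_*'}\ell=O(L^{-1-c}).\tag{6.3}$$
Since $2L=\log(\ell^2/a^2)$, it follows that
$$\tau L'=\frac1{8L}+O(L^{-1-c}).\tag{6.4}$$
We have replaced $L_j$ by $L(t)$, which differs from it by $O(1/L)$.

*So the neck becomes more slender.* More precisely,
$$\frac{\tau_{j+1}}{\tau_j},\ \frac{a_{j+1}^2}{a_j^2},\ \frac{\ell_{j+1}^2}{\ell_j^2}=1-\theta+o(1),\qquad\alpha_{j+1}-\alpha_j=o(\ell_j),\qquad L_{j+1}^2\ge L_j^2+\frac\theta8.\tag{6.5}$$
This has four consequences.

- Condition (b) holds, and $\sum_j\varepsilon_j=o(1)$.
- $U_j\ell_j^{7/8}$ increases with $j$.
- $\varepsilon_j^kU_j$ increases geometrically for $0\le k\le2$.
- $\mathcal R_{j+1}$ lies in $\mathcal R_j$ and in the rectangle of (5.2) for step $j$.

The last point uses $(s_0+\sigma)\sqrt{1-\theta}<s_0-3\sigma$. This is where the lost analyticity is recovered.

**Step 2: the profile.** Sum (5.2) over the previous steps and use (2.1). On $\mathcal R_n$ we get $Z_\alpha=1+o(1)$ and
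$$|u_z|\le Ch^{-1/2}+C_{M,K}\sum_{j<n}\varepsilon_jU_j\le\varepsilon_n^{1/4}U_n .$$

Let $i=\max(0,n-N)$. By (5.2), on $\mathcal R_n$,
$$Q(t_n)=Q(t_i)+o(a_i^2/\tau_i),\qquad S(t_n)=Q(t_i)\big(D(t_i)-(t_n-t_i)\big)+o(a_i^2).\tag{6.6}$$

If $n\le N$, then (2.1), (6.5) and (6.6) give (6.2) with $p=(1-\theta)^n$ and error $o(1)$.

If $n>N$, put $q=(1-\theta)^N$. Then $t_n-t_i=\tau_i(1-q+o(1))$, and the two rescaled coordinates satisfy $y_i=\sqrt q\,y_n+o(1)$. At time $t_i$, the choice of frame and Cauchy's estimates applied to (6.2) give
$$D/\tau_i=1+y_i^2+O(|y_i|^3),\qquad\tau_iQ/a_i^2=1+O(|y_i|).$$
Substitution in (6.6) yields (6.2) with $p=0$ and error $O(K^3\sqrt q)+o(1)$. Take $N$ large, and then $h$ large.

In both cases $S\le1+o(1)$ at the real points of $\mathcal R_n$.

**Step 3: the global geometry.** The bands $I_j=\{|\alpha-\alpha_j|\le K\ell_j\}$ decrease with $j$. For a label $x$, let $m=m(x)$ be the last index $\le n$ with $x\in I_m$. Put $m=0$ if there is none.

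At time $t_m$, for $|\lambda|<s_0\ell_m/h$,
$$\operatorname{def}_xX=o(1),\qquad[X\circ P_\lambda-X]_x\le C(s_0+1/K)+o(1),\qquad\tfrac34a_m\le\rho_m(x)\le1+o(1).\tag{6.7}$$
If $x\notin I_0$, this follows from (P1). Otherwise it follows from (6.1), (6.2) and $Z_\alpha=1+o(1)$. Indeed, the cell has axial length $O(Ka_m)=o(\sigma\ell_m)$, so each rescaled axial derivative gains a factor $o(1)$.

For the same reason, and because $u_r=-Q/(2\sqrt S)$,
$$|u(t_m)\circ P_\lambda|_{2,x}\lesssim U_m/\omega_m(x)\qquad\text{if }x\in I_0.\tag{6.8}$$
Both (6.7) and (6.8) also hold on doubled cells. Fix $s_0$ so that $Cs_0\le c_1/4$.

For $m\le j<n$, (6.5) gives $\omega_j(x)\gtrsim K\ell_m/\ell_j$. By (4.1), the change of $X\circ P_\lambda$ during step $j$ has cell norm at most
$$\theta\tau_j(M+1)U_j\,\omega_j^{-1/8}\le2\theta(M+1)\,\omega_j^{-1/8}\rho_j(x).$$
These changes, relative to $\rho_j(x)$, sum to $O(MK^{-1/8})$. So $\rho_j(x)/\rho_m(x)=1+O(MK^{-1/8})$ for $m\le j\le n$, and the cells at $x$ at these times are comparable.

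The first two quantities in (6.7) also change by $O(MK^{-1/8})$. For $K$ large in terms of $M$, this proves (a).

**Step 4: the velocity.** On the cell at $x$, write
$$u(t_n)=u(t_m)+\sum_{m\le j<n}\big(u(t_{j+1})-u(t_j)\big).$$
Where the cells are comparable, converting the norm $\|\cdot\|_{1/8}$ from frame $j$ to frame $n$ costs a factor $C(\ell_j/\ell_n)^{5/8}$. By Step 1,
$$(\ell_j/\ell_n)^{5/8}U_j\le(\ell_n/\ell_j)^{1/4}U_n.\tag{6.9}$$

Consider the term $u(t_m)$. The labels outside $I_0$ contribute $O(U_n)$, by (2.1) and (6.9).

For $x\in I_0$ we have $\omega_n\approx\omega_m\ell_m/\ell_n$. Then (6.8) and the monotonicity of $U\ell^{7/8}$ bound the cell norm by $CU_n\omega_n^{-7/8}$. Since $\int(1+|y|)^{-3/2}dy<\infty$, these labels also contribute $O(U_n)$. So the first term has norm at most $C_1U_n$, with $C_1$ *independent of $M$*.

The $j$-th increment occurs only where $\omega_j\gtrsim K$. By (4.2), its norm on that set, in frame $j$, is at most $C_M(K^{-1/16}+\varepsilon_j)U_j$. Summing with (6.9) gives
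$$\|u(t_n)\|_{1/8,s_0}\le\big(C_1+C_MK^{-1/16}+o(1)\big)U_n .$$
Choose $M=C_1+1$, then $\theta$, and then $K$. This proves (c).

**Step 5: gravity.** For all $j\le n$ we have $\rho_n\lesssim K\rho_j$. For $j\ge m$ this is Step 3. For $j<m$, use $\rho_n\approx\rho_m\lesssim Ka_m\le Ka_j\le2K\rho_j$.

So norms can be converted on all of $\Gamma_0$, with a constant depending on $K$. Since $b(t_n)=g(x_3-\Lambda)+g\int_0^{t_n}u_3\,dt$ and $t_n\le2$, (4.1) and (6.9) give
$$\|b(t_n)\|_{1/8,s_0}\le gC(h)U_n .$$
As $\varepsilon_n^2U_n\ge\varepsilon_0^2U_0$, the inequality in (d) holds for all $n$ once $g$ is small in terms of $h$. The conditions on $\psi$ follow from (2.3) and Proposition 5. ∎

## 7. Proof of Theorem 1

By (6.5), $t_n\uparrow T<\infty$ and $\alpha_n\to\alpha_\infty$. The surface is embedded throughout each step, as the image of $\Gamma(t_n)$ under the bi-Lipschitz map $\Phi$ of Lemma 3. Iterating (P3) with Cauchy's estimates gives the $H^k$ regularity. From now on, $o(1)$ refers to $t\uparrow T$.

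*The singular set.* By (6.3) and (6.4), $L\to\infty$, $U=\tau^{-1/2+o(1)}$ and $\ell=\tau^{1/2+o(1)}$. Hence $\int^TU\,dt<\infty$, and $X$ converges uniformly. The circle $\{\alpha=\alpha_\infty\}$ lies in every $I_n$, so it collapses to a point.

On a compact set of labels disjoint from this circle, Step 3 bounds $\rho_n$ from below. There (4.1) gives $u=O(U)$ in $C^{2,1/2}$, and (4.3) gives
$$u_t=O(U^2\sqrt\ell)=O(\tau^{-3/4+o(1)})\quad\text{in }C^{1,1/2}.$$
Both bounds are integrable in time. The bound $\operatorname{def}_xX\le c_0$ passes to the limit, which is therefore an embedding off the circle. This proves part 1.

*The rates.* By (6.3) and (6.4),
$$L=(\tfrac12+o(1))\sqrt{|\log\tau|},\qquad\log\frac\tau{\ell^2}=o(L),\qquad T-t=\tau\Big(1+\frac{1+o(1)}{4L}\Big).\tag{7.1}$$

*The profile.* For any fixed number of steps, the errors in (6.6) tend to zero as $L\to\infty$. This also holds at times between the $t_n$. Letting the number of steps grow in Step 2 shows that $S/a^2\to1+y^2$ locally uniformly, with derivatives. Since $\sum\varepsilon_j<\infty$, (5.2) shows that $Z_\alpha$ converges on the neck to a constant close to $1$. This constant is absorbed into the length $\ell$ in the statement.

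*The least radius.* By (6.2), Step 3 and the profile limit, for $t$ near $T$ the minimum of $S$ on $\mathcal M$ is attained at a unique $y_{\min}=o(1)$.

By (5.1), $\partial_t\log Q=O(1/(L\tau))$ in $C^1_y$ near the neck. Since $D_\alpha(\alpha_*)=0$, for $t\in[t_n,t_{n+1}]$ we get
$$\ell|\partial_\alpha\log S(\alpha_*)|=\ell|\partial_\alpha\log Q(\alpha_*)|\le C\Big(\frac\ell h+\sum_{j\le n}\frac\ell{L_j\ell_j}\Big)\le\frac CL .$$
Thus $y_{\min}=O(1/L)$, and
$$-\frac{2R_{\min}'}{R_{\min}}=\frac1{D(y_{\min})}=\frac{1+O(L^{-2})}\tau .$$
With (7.1) this is (1.2), which completes part 2.

At the neck, the azimuthal curvature has modulus $1/R_{\min}$, while $u_r=R_{\min}'$ and $u_z=o(U)$. Integrating (1.2) gives part 3. ∎

## 8. Proof of Theorem 2

We use a slit of width about $\kappa^2$, where $\kappa$ is small. Its walls meet in time about $\kappa^2$, which is too short for the sharply curved bottom to deform. Notation is local to this section. Constants may depend on $g$ but not on $\kappa$.

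### Equations

Let $z(w,t)$ map the lower half-plane conformally onto the fluid. Put $J=1/z_w$, and let $q=(u_1-iu_2)\circ z$ be the conjugate velocity. Let $\Pi$ be the projection onto negative frequencies. On the real line, (1.1) is equivalent to Dyachenko's system [9]:
$$z_t+Fz_w=0,\qquad J_t+FJ_w=F_wJ,\qquad q_t+Fq_w+J\partial_w\Pi|q|^2=ig(1-J),$$
where $F=\Pi(q\bar J-\bar qJ)$.

Particles move along the real line with the real velocity $B=F+\bar qJ$. The last equation can be written
$$q_t+Bq_w=J\big(E(q,q)-ig\big)+ig,\qquad E(p,q)=\bar pq_w-\partial_w\Pi(\bar pq).\tag{8.1}$$
This is a form of Wu's identity for the acceleration [18]. On negative frequencies $\xi_1,\xi_2$, the symbol of $E$ is $-i\min(|\xi_1|,|\xi_2|)$.

### Data

Let $m$ be smooth and even, zero on $[-2,2]$ and positive elsewhere. We require $m-1\in C_c^\infty$ and $\int(m-1)=-\pi\kappa^2$. Such an $m$ is obtained from a fixed function by an $O(\kappa^2)$ change away from $[-3,3]$.

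Let $m_\kappa$ be the convolution of $m$ with the Gaussian of mass one and width $\kappa$. Define
$$z_0'=1+2\Pi(m_\kappa-1)-\frac{i\kappa^2}{w-i\kappa},\qquad q_0=-\frac{iw^2}{(w-i)^4}.$$
On the real line,
$$\operatorname{Re}z_0'(\beta)=m_\kappa(\beta)+\frac{\kappa^3}{\beta^2+\kappa^2}>0,\qquad V(\beta):=\operatorname{Re}q_0(\beta)=-\frac{4\beta^3(1-\beta^2)}{(1+\beta^2)^4}.$$
So the initial curve is a graph. Since $\operatorname{Re}z_0'-1$ has mean zero, we can take $z_0-w\in H^\infty$. The data are symmetric about the vertical axis.

On $(0,1)$ the function $\beta V'/V$ has negative derivative, and $V\ge0$ on $[1,\infty)$. Hence $V$ has a unique minimum $-\mu<0$ on $(0,\infty)$, and it is nondegenerate.

On $(-2,2)$, the function $1+2\Pi(m-1)$ is $i$ times an odd function with derivative $\pi^{-1}\int m(\beta)(\beta-w)^{-2}d\beta>0$. Hence for small $w$ with $|\operatorname{Im}w|\le\kappa/2$, and some $k\approx1$,
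$$z_0'=ikw-\frac{i\kappa^2}{w-i\kappa}+O\big((|w|+\kappa)^2\big).$$
The main term is $i\kappa(k\zeta-(\zeta-i)^{-1})$ with $\zeta=w/\kappa$, and it has no real zeros. Therefore, for some fixed $s_1,c>0$,
$$|z_0'|\gtrsim\min(1,\kappa+|w|)\quad(|\operatorname{Im}w|\le2s_1\kappa),\qquad-\frac\pi2+c\le\arg z_0'(\beta)\le\frac\pi2\quad(\beta\ge0).\tag{8.2}$$
For the second bound, note that $\operatorname{Im}z_0'>0$ on $[C\kappa,2+c]$, while $\operatorname{Re}z_0'\gtrsim|z_0'|$ on the rest of $[0,\infty)$.

### Existence

For $s\le s_1$ use the algebra norms $\|f\|_s=\|e^{s\kappa|\xi|}\hat f\|_{L^1\cap L^2}$, with constants adjoined. A derivative costs $1/(\kappa\delta)$ when $s$ drops by $\delta$. The symbol of $E$ gives
$$\|E(p,q)\|\lesssim\min\big(\|p_w\|\|q\|,\ \|p\|\|q_w\|\big).$$

Apply $\|\hat f\|_1^2\lesssim\|f\|_2\|f'\|_2$ on horizontal lines. By (8.2) and the double zero of $q_0$,
$$\|J_0\|+\|J_0'/J_0\|\lesssim\kappa^{-1},\qquad\|\bar q_0J_0\|+\|q_0\|+\|q_0'\|\lesssim1 .$$

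Write $J=J_0(1+r)$ and $q=q_0+v$, where $r$ and $v$ have negative frequencies. Then $v$ satisfies (8.1), and
$$r_t=(F_w-FJ_0'/J_0)(1+r)-Fr_w .$$
On the ball $\|r\|_s\le\kappa^{1/4}$, $\|v\|_s\le\kappa^{3/4}$, we have
$$\|F\|_s+\|B\|_s\lesssim1+\|v\|_s/\kappa\lesssim\kappa^{-1/4},\qquad\|r_t\|_{s-\delta}\lesssim\kappa^{-5/4}/\delta,\qquad\|v_t\|_{s-\delta}\lesssim\kappa^{-1}/\delta .$$
The equations are polynomial, so the same multilinear estimates give Lipschitz bounds. Nishida's theorem, applied to $(\kappa^{-1/4}r,\kappa^{-3/4}v)$, gives a symmetric solution for a time $c\kappa^{7/4}\gg\kappa^2$.

Now restrict to $0\le t\le\pi\kappa^2/\mu$. Integrating the equations at successively smaller radii gives
$$\|v\|\lesssim\kappa,\qquad\|F\|+\|B\|\lesssim1,\qquad\|r\|+\|E(q,q)-E(q_0,q_0)\|\lesssim\kappa.\tag{8.3}$$

### The first contact

Let $w(\beta,t)$ be the flow of $B$. By (8.3), $w-\beta=O(\kappa^2)$, $w_\beta=1+O(\kappa)$ and $w_{\beta\beta}=O(1)$. Write the horizontal position of the particle $\beta$ as
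$$x(\beta,t)=x_0(\beta)+tV(\beta)+e(\beta,t).$$
The second time derivative of $e$ is the real part of the right side of (8.1), evaluated at $w(\beta,t)$. This is $O(\kappa^{-1})$, and its $\beta$-derivative is $O(\kappa^{-2})$. Since $e$ is odd,
$$|e|\lesssim\kappa^2\min(|\beta|,\kappa).$$
On compact subsets of $(0,2)$, $J_0$ is bounded in $C^2$. There (8.3) gives $e_{tt}=O(\kappa^{-1})$ in $C^2$, and so $e=O(\kappa^3)$ in $C^2$.

We have $x_0(\beta)\ge\kappa^2\arctan(\beta/\kappa)$ for $\beta>0$. Also $V=O(\beta^3)$, and $V\ge0$ for $\beta\ge1$. Hence $x>0$ on $(0,\beta_1]\cup[1,\infty)$ for a small fixed $\beta_1$. On $[\beta_1,1]$,
$$\kappa^{-2}x(\beta,t)=\frac\pi2+\frac t{\kappa^2}V(\beta)+O(\kappa)\quad\text{in }C^2 .$$
So $x$ first vanishes on $\beta>0$ at a time $T=(\frac\pi{2\mu}+o(1))\kappa^2$. It does so at exactly one point $\beta_*$, because the minimum of $V$ is unique and nondegenerate.

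By (8.2) and $z_w=z_0'(1+O(\kappa))$, the right half of the curve is strictly monotone in one fixed direction. It is therefore regular and injective, and by symmetry so is the left half.

For $t<T$ the two halves lie on opposite sides of the axis. The curve is then embedded, and $z$ is univalent by the argument principle. At time $T$ the only double point comes from the labels $\pm\beta_*$. For $t$ near $T$ we have $x(\beta_*,t)<x(\beta_1,t)$, so the curve has already turned over. ∎
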